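# Finitely dependent processes need not be factors of iid

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lyons asked whether every invariant finitely dependent process on a nonamenable group is a factor of iid. We show that the answer is no. On the product of two regular trees of degree at least three, we give an explicit automorphism-invariant 1-dependent bond percolation that is not even a weak limit of factors of iid. Finitely dependent processes with this property also exist on every infinite residually finite Kazhdan group. The proof, like one of Holroyd, Schramm and Wilson, uses a height function, here the relative height of two coupled samples. On a single regular tree, we show that the answer is yes for Markov random fields.

## 1. Introduction

All processes take finitely many values and are indexed by the vertices or edges of a Cayley graph of a finitely generated group Γ.

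- A process is *k-dependent* if its restrictions to any two sets at distance greater than k are independent. It is *finitely dependent* if this holds for some k.
- It is a *factor of iid* (FIID) if it has the law of a measurable Γ-equivariant function of iid uniform vertex labels.
- It is a *Markov random field* if, for some k, its conditional law on any finite set, given the rest, depends only on the values within distance k of that set.

Weak convergence means convergence of finite-dimensional distributions.

After observing that his questions about trees can be asked on nonamenable groups generally, Lyons [11, Question 2.2] asks:

> Is every finitely dependent process an FIID?

### Previous results

The answer is yes on amenable groups, by the very weak Bernoulli criterion of Ornstein and Adams; see [11]. Spinka [17] proved the stronger result that on every transitive amenable graph the factor can be taken finitary.

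The known negative results only rule out factors of *bounded radius*. The first is due to Burton, Goulet and Meester [3]. Proper colorings give further examples: they cannot be bounded-radius factors [10], but they can be finitely dependent on ℤ [9] and on all bounded-degree graphs [18].

To my knowledge, no invariant finitely dependent process on any group was known not to be an FIID. The tree case of the question is recorded in [17] and, in December 2026, in [2].

### New results

Let $T_d$ be the d-regular tree, so that $T_2=\mathbb Z$. A *signing* of a graph assigns ±1 to each edge; equivalently, it is a bond percolation configuration. A square (4-cycle) is *frustrated* if its four signs have product −1.

**Theorem 1.** Let $d\ge3$ and $d'\ge2$. Let $\Gamma=\Gamma_1\times\Gamma_2$, where $\Gamma_1,\Gamma_2$ are any groups with Cayley graphs $T_d,T_{d'}$. There is a probability measure μ on signings of $G=T_d\times T_{d'}$ with the following properties.

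(a) It is an Aut(G)-invariant Markov random field in which every square is frustrated. Any two edge sets with no common endpoint are independent.

(b) It is not an FIID for Γ, and hence not an Aut(G)-equivariant FIID.

(c) If $d'\ge3$, it is not a weak limit of FIIDs. In fact, there is $\varepsilon>0$ such that in every FIID signing some square is unfrustrated with probability at least ε.

**Theorem 2.** Let Γ be finitely generated.

(a) If Γ contains $F_2\times\mathbb Z$, it carries an invariant finitely dependent process that is not an FIID.

(b) Suppose Γ contains $F_2\times F_2$, or contains an infinite Kazhdan group that has a proper subgroup of finite index. Then Γ carries an invariant finitely dependent process that is not a weak limit of FIIDs.

Part (b) covers $SL_n(\mathbb Z)$ for $n\ge3$. It also covers some hyperbolic groups, such as cocompact lattices in $Sp(n,1)$ for $n\ge2$.

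No Markov counterexample exists on a single tree. Write tower(r) for the $\lfloor r\rfloor$-fold iterated exponential of 1.

**Theorem 3.** Every $\mathrm{Aut}(T_d)$-invariant finitely dependent Markov random field on the vertices of $T_d$ is a finitary $\mathrm{Aut}(T_d)$-equivariant FIID. Its coding radius R can be made to satisfy $\mathbb P(R>r)\le1/\mathrm{tower}(cr)$ for some $c>0$ and all large r.

Theorems 1 and 2 settle Lyons's question for nonamenable groups. Its special case of non-Markov processes on a single tree is not settled here.

### Method and credit

Holroyd, Schramm and Wilson [10, §7] obstruct efficient codings of 3-colorings of $\mathbb Z^2$ in three steps:

1. The local constraints produce a height function.
2. An efficient coding would pin the height, making it stationary up to a deterministic slope.
3. A stationary height leads to a parity contradiction.

Our proof shares with their method the idea of a height-function obstruction, and has a similar outline. Chandgotia and Thorat [4] extended that method to exclude finitely dependent processes from subshifts. Here we exclude FIIDs from a subshift that does support a finitely dependent process.

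A fully frustrated signing has no height function, but the product of two such signings has one. We pin this relative height by deforming one sample continuously into an independent one.

The deformation, the use of a spectral gap with a commuting subgroup, and the separation of the two samples adapt ideas from Popa's cocycle superrigidity theory [14, 15, 16]. Once the example is known, Theorem 1(b) can also be deduced from [15].

The statements about weak limits require rigidity of *approximate* cocycles, which is Theorem 4 below. Aaserud and Popa [1] raised the problem of proving such rigidity. Gohla and Thom [7] obtained related cohomological obstructions to approximation by finite actions of certain p-adic lattices, using cosystolic expansion.

Fully frustrated signings go back to Villain [19]. Both our processes are twisted versions of the Ornstein–Weiss gradient of an iid field [13].

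## 2. The processes

### Products of trees: proof of Theorem 1(a)

Let $\mathcal F$ be the set of signings of G that frustrate every square. It is nonempty. Give sign +1 to all edges in the first direction, and give sign $(-1)^{|x|}$ to each edge $\{(x,y),(x,y')\}$, where $|x|$ is the distance from x to a root of $T_d$.

Fix $\sigma^0\in\mathcal F$, and let $(\xi_v)$ be iid uniform signs on the vertices. Define μ as the law of

$$\sigma_{uv}=\sigma^0_{uv}\,\xi_u\xi_v .$$

Then $\sigma\in\mathcal F$, and edge sets with no common endpoint are independent.

The square complex of a product of trees is simply connected. Hence every closed walk is, modulo 2, a finite sum of squares.

If $\sigma^0,\sigma^1\in\mathcal F$, it follows that $\sigma^0\sigma^1$ has product +1 around every closed walk. So $\sigma^0_{uv}\sigma^1_{uv}=\zeta_u\zeta_v$ for some vertex signs ζ, the *relative height*. Since $\zeta\xi$ has the law of ξ, the measure μ does not depend on the choice of $\sigma^0$. Automorphisms preserve $\mathcal F$, so they preserve μ.

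The same observation shows that μ is Haar measure on the coset $\mathcal F$. Given the signs outside a finite set, it is therefore uniform on the completions in $\mathcal F$. The constraints involve only squares, so μ is a Markov random field. ∎

### Kazhdan groups

Let Λ be an infinite Kazhdan group with finite generating set S and a nontrivial character $\chi:\Lambda\to\mathbb T$, where $\mathbb T$ is the unit circle. The abelianization of Λ is finite; let m be its order.

Independently for each $x\in\Lambda$, let $H(x)$ be a uniformly random m-th root of $\chi(x)$. Set

$$X_x=\big(H(xs)/H(x)\big)_{s\in S}. \tag{1}$$

This process is finite-valued and 2-dependent.

For $g\in\Lambda$, the field $(H(gx))_x$ has the law of $(wH(x))_x$, where w is any fixed m-th root of $\chi(g)$. The constant w cancels in (1), so X is invariant.

## 3. Stationary heights

In this section Γ is of one of two types.

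- **(K)** Γ is an infinite Kazhdan group with finite generating set S. Put $S_1=S$.
- **(P)** $\Gamma=\Gamma_1\times\Gamma_2$, with $\Gamma_1$ nonamenable and $\Gamma_2$ infinite. The factors have finite generating sets $S_1,S_2$. Put $S=S_1\cup S_2$.

A *relation* is a word r in the letters of S and their formal inverses that equals the identity in Γ. Its length is $|r|$.

### Connections

Let Γ act on a probability space Ω, preserving the measure. Write $(gf)(\omega)=f(g^{-1}\omega)$, and let $\|\cdot\|$ be the norm of complex $L^2(\Omega)$.

A *connection* is a family $a=(a_s)_{s\in S}$ of measurable functions $\Omega\to\mathbb T$. It describes the stationary edge field with value $xa_s$ on the directed edge $(x,xs)$. Define unitary operators

$$V_sf=a_s\cdot(sf).$$

They satisfy

$$|V_sf|=s|f|,\qquad \overline{V_sf}\cdot V_sg=s(\bar fg). \tag{2}$$

For a relation r, the corresponding product $V_r$ of these operators is multiplication by a function $a_r$. This function is the *holonomy*: the product of the edge field along the closed walk r, with backward steps inverted.

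Call a *flat* if $a_r=1$ almost surely for every relation r. In that case V is a unitary representation of Γ.

Define

$$D(a)=\inf_{h:\Omega\to\mathbb T,\ z\in\mathbb T^S}\ \max_{s\in S}\|V_sh-z_sh\|.$$

This measures how far a is from having a stationary height h with deterministic slope z. Since $|h|=1$,

$$|D(a)-D(a')|\le\max_s\|a_s-a'_s\|. \tag{3}$$

Let $z(r)$ be the word r evaluated at z. If $h$ is $\mathbb T$-valued and $\|V_sh-z_sh\|\le\delta$ for all s, then telescoping gives, for every relation r,

$$\|a_r-z(r)\|=\|V_rh-z(r)h\|\le|r|\delta. \tag{4}$$

**Theorem 4.** Consider connections on the Bernoulli shift $[0,1]^\Gamma$.

(i) If every holonomy $\sigma_r$ is almost surely constant, then $D(\sigma)=0$.

(ii) Assume (K), or assume (P) with $\Gamma_2$ nonamenable. If $\mathrm{Var}(\sigma^n_r)\to0$ for every relation r, then $D(\sigma^n)\to0$.

### Two standard facts

**Spectral gap.** The representation of a countable group on the mean-zero functions of a Bernoulli shift is contained in a multiple of the regular representation; see [12]. A Bernoulli shift restricted to a subgroup is again a Bernoulli shift. Since $S_1$ generates a nonamenable group, there is therefore a constant $C\ge1$ such that every Bernoulli shift over Γ satisfies

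$$\|f-\mathbb Ef\|\le C\max_{s\in S_1}\|sf-f\|\qquad(f\in L^2). \tag{5}$$

If $\Gamma_2$ is nonamenable, the analogous inequality holds for $S_2$.

Fix C. Call an action *good* if it satisfies (5) and, in case (P), $\Gamma_2$ acts ergodically. Bernoulli shifts are good, because infinite subgroups act ergodically on them.

**Ultrapowers** (see [5]). Given a nonprincipal ultrafilter on ℕ, a measure-preserving action on Ω has an ultrapower, which is a measure-preserving action on a probability space $\Omega^*$.

The bounded measurable functions on $\Omega^*$ are, up to null sets, the ultralimits of uniformly bounded sequences of measurable functions on Ω. Ultralimits commute with expectation, continuous pointwise operations and the action. Every $\mathbb T$-valued function is an ultralimit of $\mathbb T$-valued functions.

We use two consequences.

- If a is the ultralimit of connections $a^n$, then $D(a)$ is the ultralimit of $D(a^n)$. For one inequality, take ultralimits of nearly optimal pairs $(h_n,z^n)$. For the other, represent a given h by a sequence.
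- Inequality (5) passes to $\Omega^*$, first for bounded functions and then by density. So does its analogue for $S_2$, which implies ergodicity of $\Gamma_2$. Under the hypotheses of Theorem 4(ii), the ultrapower of a Bernoulli shift is therefore good.

### Three lemmas

**Lemma 5 (rounding).** Consider a connection over a good action, and let $S'$ be $S_1$ or S. Suppose that $\|f\|=1$ and $\|V_sf-z_sf\|\le\delta$ for all $s\in S'$, where $z_s\in\mathbb T$. Put $h=f/|f|$, with $h=1$ where $f=0$. Then

$$\|f-h\|\le2C\delta,\qquad \|V_sh-z_sh\|\le5C\delta\quad(s\in S').$$

*Proof.* By (2), $\|s|f|-|f|\|\le\delta$ for $s\in S'$. So (5) gives $1-(\mathbb E|f|)^2\le C^2\delta^2$. Since $0\le\mathbb E|f|\le1$,

$$\|f-h\|^2=2-2\mathbb E|f|\le2C^2\delta^2 .$$

The second bound follows from the triangle inequality and $C\ge1$. ∎

The next lemma says that a nearly stationary height can be made exactly stationary.

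**Lemma 6 (gap).** There is $\eta>0$ such that every flat connection a over a good action has $D(a)=0$ or $D(a)\ge\eta$.

*Proof.* We choose η separately in the two cases. Suppose $D(a)<\eta$, and take $h,z$ with $\|V_sh-z_sh\|<\eta$ for all $s\in S$.

*Case (P).* Put $\theta=1/(15C^2)$ and $\eta=\theta/\sqrt{|S_1|}$. Let E be the spectral subspace, for the interval $[0,\theta^2]$, of the positive operator

$$L=\sum_{s\in S_1}(V_s-z_s)^*(V_s-z_s).$$

Since $\langle Lh,h\rangle<\theta^2$, the space E is nonzero.

We claim that E is one-dimensional. Let $f_1,f_2\in E$ be unit vectors. They satisfy the hypothesis of Lemma 5 with $S'=S_1$ and $\delta=\theta$. Let $h_1,h_2$ be their roundings, and put $u=\bar h_1h_2$.

By (2), $\|su-u\|\le10C\theta$ for $s\in S_1$. Since $|u|=1$, inequality (5) gives $|\mathbb Eu|\ge1-10C^2\theta$. Hence

$$|\langle f_1,f_2\rangle|\ge1-10C^2\theta-4C\theta>0 .$$

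No two unit vectors of E are orthogonal, which proves the claim.

Let φ be a unit vector spanning E. By flatness, each $V_t$ with $t\in S_2$ commutes with L. So $V_t\varphi=w_t\varphi$ for some $w_t\in\mathbb T$. By (2), $|\varphi|$ is $\Gamma_2$-invariant, and ergodicity gives $|\varphi|=1$.

For $s\in S_1$, the vector $V_s\varphi$ has the same eigenvalues $w_t$. By (2), the function $\bar\varphi\cdot V_s\varphi$ is $\Gamma_2$-invariant, hence constant. Thus φ is a $\mathbb T$-valued eigenvector of every $V_s$ with $s\in S$, and $D(a)=0$.

*Case (K).* Let κ be a Kazhdan constant for S. That is, a unitary representation has a nonzero invariant vector whenever some unit vector is moved less than κ by every $s\in S$.

By (4) and flatness, z belongs to

$$K_\eta=\{y\in\mathbb T^S:\ |y(r)-1|\le|r|\eta\ \text{ for every relation }r\}.$$

As $\eta\downarrow0$, these compact sets decrease to the set of characters of Γ. Choose $\eta<\kappa/2$ so small that every point of $K_\eta$ is within $\kappa/2$ of some character, in the maximum norm.

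Let ρ be such a character for z. The representation $\bar\rho V$ moves h by less than κ, so there is a unit vector φ with $V_s\varphi=\rho(s)\varphi$ for all s. Lemma 5 with $\delta=0$ gives $D(a)=0$. ∎

The last lemma passes from the relative height of two independent samples to a height for one of them. It is a quantitative form of the weak mixing step in [14, 16]; see also [6].

**Lemma 7 (separation).** Let σ and σ′ be connections on Bernoulli shifts $\mathcal X$ and $\mathcal Y$. Define a connection on $\mathcal X\times\mathcal Y$ by $a_s(x,y)=\sigma_s(x)\sigma'_s(y)$. Then

$$D(\sigma)\le65C^2D(a).$$

*Proof.* Write $V_s,V'_s$ for the operators of σ and σ′. Let $\delta>D(a)$, and take $h,z$ with $\|(V_s\otimes V_s')h-z_sh\|\le\delta$ for all s.

On the Bernoulli shift $\mathcal X^2\times\mathcal Y^2$, define

$$B(x,x',y,y')=h(x,y)\,\overline{h(x',y)}\,h(x',y')\,\overline{h(x,y')} .$$

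The function $sh$ is within δ of $z_s\bar a_sh$. The four resulting factors $z_s\bar a_s$ cancel in B, so $\|sB-B\|\le4\delta$. By (5),

$$1-|\mathbb EB|^2\le16C^2\delta^2 .$$

Take a singular value decomposition $h=\sum_i\sqrt{\lambda_i}\,f_i\otimes g_i$. Here $(f_i)$ and $(g_i)$ are orthonormal, $\lambda_1\ge\lambda_2\ge\cdots$, and $\sum_i\lambda_i=1$. Then $\mathbb EB=\sum_i\lambda_i^2\in[0,\lambda_1]$, so $1-\lambda_1\le16C^2\delta^2$. Consequently,

$$\|h-f_1\otimes g_1\|^2=2-2\sqrt{\lambda_1}\le32C^2\delta^2 .$$

It follows that $\|V_sf_1\otimes V'_sg_1-z_sf_1\otimes g_1\|\le13C\delta$. Therefore

$$\min_{w\in\mathbb T}\|V_sf_1-wf_1\|^2=2-2|\langle V_sf_1,f_1\rangle|\le2-2|\langle V_sf_1,f_1\rangle\langle V'_sg_1,g_1\rangle|\le(13C\delta)^2 .$$

Apply Lemma 5 to $f_1$ with $S'=S$, and let $\delta\downarrow D(a)$. ∎

### Proof of Theorem 4

Let $U,U',W$ be independent fields of iid uniform labels on Γ. Together they form a Bernoulli shift Ω. For $\tau\in[0,1]$, set

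$$U^\tau_x=\begin{cases}U'_x&\text{if }W_x<\tau,\\ U_x&\text{otherwise.}\end{cases}$$

Each $U^\tau$ is iid. Almost surely $U^0=U$ and $U^1=U'$.

Given a connection σ on $[0,1]^\Gamma$, define connections on Ω by

$$a^\tau_s=\sigma_s(U)\,\overline{\sigma_s(U^\tau)} .$$

They have three properties.

1. *The function $\tau\mapsto D(a^\tau)$ is continuous and vanishes at 0.* For bounded f depending on finitely many labels, $\tau\mapsto f(U^\tau)$ is continuous in $L^2$. Such f are dense and every $U^\tau$ has the same law, so continuity holds for all $f\in L^2$. Now use (3) and $a^0=1$.

2. *$D(\sigma)\le65C^2D(a^1)$.* This is Lemma 7, with U as the first coordinate and $(U',W)$ as the second.

3. *For every relation r and every τ,*
$$\|a^\tau_r-1\|=\|\sigma_r(U)-\sigma_r(U^\tau)\|\le2\sqrt{\mathrm{Var}(\sigma_r)} .$$

For (i), property 3 shows that every $a^\tau$ is flat. By Lemma 6, the continuous function $D(a^\tau)$ avoids $(0,\eta)$. It starts at zero, so it vanishes identically. Property 2 gives $D(\sigma)=0$.

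For (ii), let $a^{n,\tau}$ be the connections built from $\sigma^n$, and suppose $D(\sigma^n)\not\to0$. By property 2, there is $\beta\in(0,\eta)$ with $D(a^{n,1})\ge\beta$ along a subsequence. By property 1, along that subsequence we can choose $\tau_n$ with

$$D(a^{n,\tau_n})=\beta .$$

Let a be the ultralimit of these connections. It is flat by property 3, it is defined over a good action, and $D(a)=\beta$. This contradicts Lemma 6. ∎

*Remark.* Suppose in (ii) that $\sigma^n_r\to1$ in $L^2$ for every relation r. By (4), all limit points of the corresponding slopes $z^n$ are characters. Hence $\sigma^n$ is asymptotically equal to a sequence of flat connections. For these Bernoulli actions, every approximate circle-valued cocycle therefore comes from genuine cocycles, which is the property sought in [1].

## 4. Proofs of Theorems 1 and 2

### Theorem 1(b) and (c)

An FIID signing gives a connection on $[0,1]^\Gamma$: let $\sigma_s$ be the sign of the edge $\{1,s\}$.

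Fix $s\in S_1$ and $t\in S_2$, and put $r_0=sts^{-1}t^{-1}$. The holonomy $\sigma_{r_0}$ is the product of the signs around a square. Every slope z has $z(r_0)=1$, so (4) gives the parity obstruction

$$\|\sigma_{r_0}-1\|\le4D(\sigma). \tag{6}$$

Suppose that an FIID signing frustrates every square almost surely. Every closed walk is a sum of squares modulo 2, so every holonomy is constant. Theorem 4(i) gives $D(\sigma)=0$. But the left side of (6) equals 2. This proves (b).

Now let $d'\ge3$, and suppose that no ε as in (c) exists. Then there are FIID signings $\sigma^n$ in which each square is frustrated with probability tending to one. Every holonomy then converges in probability to a constant, so Theorem 4(ii) gives $D(\sigma^n)\to0$. The left side of (6) tends to 2, a contradiction.

So ε exists. A sequence converging weakly to μ would frustrate each square with probability tending to one, and there are only finitely many Γ-orbits of squares. Hence μ is not a weak limit of FIIDs. ∎

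*Remark.* Hard constraints are not essential. For $d'\ge3$, flip each sign of a sample of μ independently with probability $p\in(0,\varepsilon/4)$. The result is invariant and 1-dependent, and has finite energy. Each square is unfrustrated with probability at most $4p<\varepsilon$, so it is still not a weak limit of FIIDs.

### The process (1) is not a weak limit of FIIDs

Suppose it is. The approximating FIIDs give connections $\sigma^n$ on $[0,1]^\Lambda$ such that, in $L^2$,

$$\sigma^n_r\to1\ \text{ for every relation }r,\qquad(\sigma^n_s)^m\to\chi(s)\ \text{ for every }s\in S.$$

By Theorem 4(ii), there are $\mathbb T$-valued functions $h_n$ and slopes $z^n$ with

$$\|\sigma^n_s\cdot(sh_n)-z^n_sh_n\|\to0. \tag{7}$$

Pass to a subsequence along which $z^n\to z$. By (4), z defines a character of Λ. Since m is the order of the abelianization, $z_s^m=1$ for every s.

Put $g_n=h_n^m$. Taking m-th powers in (7) gives

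$$\|\chi(s)\,sg_n-g_n\|\to0. \tag{8}$$

So $g_n\otimes\bar g_n$ is asymptotically invariant on the square of the Bernoulli shift. It has modulus one, so (5) gives $|\mathbb Eg_n|^2\to1$.

Taking expectations in (8) gives $(\chi(s)-1)\mathbb Eg_n\to0$. Thus $\chi(s)=1$ for every s, contrary to the choice of χ. ∎

### Theorem 2

First we find a subgroup $\Lambda\le\Gamma$ carrying a vertex process of the required kind.

For $\Lambda=F_2\times\mathbb Z$ or $F_2\times F_2$, use Theorem 1 and record at each vertex x the tuple $(\sigma_{x,xs})_{s\in S}$.

A Kazhdan group with a proper subgroup of finite index has a nontrivial finite quotient. Let Λ be the preimage of a nontrivial cyclic subgroup of that quotient. It has finite index, so it is an infinite Kazhdan group, and it has a nontrivial character. Use the process (1).

Now place independent copies of the process on the left cosets of Λ in Γ. The result is Γ-invariant. It is finitely dependent, because the generators of Λ have bounded length in Γ.

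The restriction to Λ of an FIID for Γ is an FIID for Λ, since $[0,1]^\Gamma$ is a Bernoulli shift over Λ. Restriction also preserves weak convergence. So the process on Γ inherits the required negative property. ∎

## 5. Markov fields on a tree: proof of Theorem 3

Every vertex starts with a private sample of the whole process. We glue these samples together in finitely many rounds, scheduled by the following result.

**Tower coloring** [10, Theorem 6]. Every graph of maximum degree Δ has a proper $(\Delta+1)$-coloring that is an automorphism-equivariant finitary FIID. Its coding radius satisfies $\mathbb P(R>r)<1/\mathrm{tower}(cr)$, with $c=c(\Delta)>0$.

Let ν be the given law on $T=T_d$. Choose $k\ge1$ bounding both its dependence range and its Markov range.

We split each vertex label into several independent labels. One of them orders the vertices and is used to break all symmetries. We may also use iid edge labels, which are a bounded-radius factor of vertex labels. Each vertex gives a fresh uniform variable to each incident edge, in the order of its neighbors, and each edge adds its two variables modulo 1.

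For an edge e, let $N_e$ be the set of vertices within distance k of an endpoint of e. Form the bounded-degree graph on the edges of T in which distinct e and e′ are adjacent when $\mathrm{dist}(N_e,N_{e'})\le k$. Color it with colors $1,\dots,q$ using the tower coloring. Condition on this coloring and on the ordering labels.

Let $T^{(j)}$ be the spanning forest of edges with colors at most j. For each component K of $T^{(j)}$, we construct a configuration $X^K$ on **all of T**. At each stage j, these configurations will be independent, each with law ν.

**Stage 0.** Each vertex v samples ν on a fixed rooted, ordered copy of T. It transports the sample to $(T,v)$ by the order-preserving isomorphism. By invariance, the result $X^{\{v\}}$ has law ν. The value $X^{\{v\}}(x)$ uses only labels within distance $\mathrm{dist}(v,x)$ of v.

**Stage j.** Let K be a component of $T^{(j)}$, and let $E_K$ be its set of edges of color j. Deleting $E_K$ from T divides T into regions. Each region contains exactly one component $K'\subseteq K$ of $T^{(j-1)}$. Put $N=\bigcup_{e\in E_K}N_e$.

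Outside N, let $X^K$ agree with $X^{K'}$ on the region of $K'$. Since T is a tree, distinct regions are at distance greater than k once N is removed. By induction and k-dependence, the configuration defined so far has the ν-marginal on $T\setminus N$.

Now fill each $N_e$ independently, using the label of e. Use the ν-conditional law given the values outside $N_e$ within distance k of it. These values lie outside N, by the choice of coloring.

Under ν, this kernel is also the conditional law on $N_e$ given all other values, including those in the other sets $N_{e'}$. By successive conditioning, the fillings under ν are conditionally independent given the values outside N, with exactly these kernels. Hence $X^K$ has law ν.

Different components K use disjoint collections of earlier samples and edge labels, so their configurations are independent.

At stage q there is a single component, and its configuration X has law ν. Every step is equivariant.

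**Locality.** Let $K_j(v)$ be the component of v in $T^{(j)}$. We claim that $X^{K_j(v)}(x)$ is determined by the labels and colors within distance

$$\mathrm{dist}(v,x)+(4k+2)j$$

of v. This holds for $j=0$.

For the induction step, put $K=K_j(v)$, and let y be the vertex of K nearest to x. It lies on the path from v to x. The colors within distance $\mathrm{dist}(v,x)+k+1$ of v determine y, and determine whether $x\in N$.

If $x\notin N$, then $X^K(x)=X^{K_{j-1}(y)}(x)$. Apply the induction hypothesis at y. Since $\mathrm{dist}(v,y)+\mathrm{dist}(y,x)=\mathrm{dist}(v,x)$, the radius

$$\mathrm{dist}(v,x)+(4k+2)(j-1)+k+1$$

around v suffices.

If $x\in N_e$ for some $e\in E_K$, its value depends on the labels of e and $N_e$, and on values outside N within distance $3k+1$ of x. This adds at most $3k+1$ to the preceding radius, and the claim follows.

Taking $x=v$ and $j=q$, we see that $X(v)$ is determined by the labels and colors within distance $(4k+2)q$. This involves a bounded number of colors, each with a tower tail for its coding radius. A union bound gives the stated estimate, after decreasing c. ∎
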